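\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\stsys}{\mathrm{stsys}_2}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Ahat}{\hat{\mathbf{A}}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Prescribing the stable norm in positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

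\begin{document}

\begin{abstract}
For every closed simply connected manifold $M$ of dimension at least five, we determine which norms on $H_2(M,\R)$ are limits of stable norms of metrics with scalar curvature at least one. The only constraints are those given by Dirac operators, with their exact constants. This yields a formula for the optimal stable 2--systole bound on $M$. We also show that the product metric on $(S^2)^n$ is not extremal for any $n\geq 2$.
\end{abstract}

\maketitle

\section{Introduction}
On simply connected manifolds of dimension at least five, the Dirac operator decides whether a metric of positive scalar curvature exists, by the theorems of Gromov--Lawson \cite{GL} and Stolz \cite{Stolz92}. Twisted Dirac operators also limit the two--dimensional size of such metrics \cite{Gromov}. We prove that, as far as the stable norm on $H_2$ is concerned, these quantitative obstructions are complete as well.

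Let $(M,g)$ be a closed Riemannian manifold. The \emph{stable norm} $\|\cdot\|_g$ of a class in $H_2(M,\R)$ is the infimal area of a real cycle representing it. Its dual is the \emph{comass norm} $\|\cdot\|_g^*$ on $H^2(M,\R)$ \cite{Federer}. Given any norm on $H_2(M,\R)$, let $\lambda_1$ be the least norm of a nonzero integral class. For the stable norm, $\lambda_1$ is the \emph{stable 2--systole} $\stsys(g)$.

Minimal surface methods give sharp 2--systole bounds in positive scalar curvature on 3--manifolds \cite{BBN} and on $S^2\times T^n$ for $n\leq5$ \cite{Zhu}. Dirac operators have recently given the following results, which reach simply connected manifolds.
\begin{itemize}
\item Spin 2--essential manifolds: Stryker \cite{Stryker} proved that $\scal\geq1$ bounds $\stsys$, and asked how much can be gained by using bundles of higher rank in place of line bundles. Tsiamis \cite{Tsiamis} extended the bound to a large class of spin$^c$ manifolds.
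\item $\CP^n$: Cecchini--Hirsch--Zeidler \cite{CHZ} showed that the Fubini--Study metric is extremal. See also \cite{Kumar}, and \cite{Tsiamis} for some other Fano manifolds.
\item $(S^2)^n$: Kumar \cite{Kumar} showed that $\scal\geq 2n$ implies $\stsys=O(n\log n)$, and $\stsys\leq8\pi$ when $n=2$. Both \cite{Stryker} and \cite{Kumar} expect the sharp bound for $n=2$ to be $4\pi$, the value for the product metric.
\end{itemize}

The sharp form of the underlying estimate is as follows. For $M$ closed and oriented of dimension $d$, put
\[ \ind_M(c)=\int_M e^{c/2}\Ahat(M),\qquad \cI(M)=\{c\in H^2(M,\Z): c\equiv w_2(M)\bmod 2,\ \ind_M(c)\neq0\}. \]
The set $\cI(M)$ is empty if $d$ is odd or $M$ is not spin$^c$. By \cite[\S3]{CHZ}, every metric $g$ satisfies
\begin{equation}\label{eqn:dirac}
\min_M\scal(g)\leq 2\pi d\,\|c\|_g^*\qquad\text{for all }c\in\cI(M),
\end{equation}
and equality with $\|c\|_g^*\neq0$ forces $g$ to be K\"ahler--Einstein. One might therefore expect \eqref{eqn:dirac} to be far from optimal on most manifolds.

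\subsection{Main results}
We prove the converse of \eqref{eqn:dirac}.

\begin{theorem}\label{thm:main}
Let $M$ be a closed simply connected manifold of dimension $d\geq5$ that admits a metric of positive scalar curvature. A norm $\|\cdot\|$ on $H_2(M,\R)$ is a limit of stable norms of metrics with $\scal\geq1$ if and only if its dual norm satisfies
\[ 2\pi d\,\|c\|^*\geq1\qquad\text{for all }c\in\cI(M). \]
\end{theorem}

There is no spin or essentialness hypothesis. Limits cannot be avoided, because of the rigidity in \eqref{eqn:dirac}. On these manifolds, Theorem \ref{thm:main} answers Stryker's question: neither higher rank bundles nor any other method can improve the bound on $\stsys$ that follows from \eqref{eqn:dirac}.

We now give some consequences for the optimal constant
\[ \mathfrak{s}(M)=\sup\{\stsys(g):\scal(g)\geq1\}. \]

\subsubsection{The optimal constant}
Computing $\mathfrak{s}(M)$ becomes a problem in the geometry of numbers.

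\begin{theorem}\label{thm:const}
Let $M$ be as in Theorem \ref{thm:main}, with $b_2(M)\geq1$. Then
\[ \mathfrak{s}(M)=2\pi d\,\sup_{\|\cdot\|}\Big(\lambda_1(\|\cdot\|)\inf_{c\in\cI(M)}\|c\|^*\Big), \]
where the supremum is over all norms on $H_2(M,\R)$. It is finite if and only if $M$ is spin$^c$ and the polynomial $\ind_M$ is not identically zero. If $H^2(M,\Z)=\Z x$, then
\[ \mathfrak{s}(M)=2\pi d\,\inf\{k>0:kx\in\cI(M)\}. \]
\end{theorem}

The finiteness, when it holds, is contained in \cite{Stryker,Tsiamis}. As an example, let $M$ be a simply connected spin 6--manifold with $H^2(M,\Z)=\Z x$. Then $\mathfrak{s}(M)$ equals $24\pi$ if $p_1x\neq4x^3$, equals $48\pi$ if $p_1x=4x^3\neq0$, and is infinite if $p_1x=x^3=0$.

\subsubsection{Products of 2--spheres}
The product metric misses the optimal constant by a factor of at least $n$.

\begin{theorem}\label{thm:s2n}
For $n\geq3$ and $\eps>0$, there is a metric $g$ on $(S^2)^n$ with $\scal(g)\geq2n$ and $\stsys(g)\geq4\pi n-\eps$.
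\end{theorem}

Thus Kumar's bound has the right order up to the logarithm. A positive answer to the lattice question \cite[Question 1]{Kumar} would make $4\pi n$ the exact constant. Theorem \ref{thm:main} does not apply in dimension four, but an explicit construction shows that the expected bound fails there too.

\begin{theorem}\label{thm:s2s2}
For $\eps>0$, there is a metric $g$ on $S^2\times S^2$ with $\scal(g)\geq4$ and $\stsys(g)\geq6\pi-\eps$.
\end{theorem}

We do not know where in $[6\pi,8\pi]$ the optimal constant for $S^2\times S^2$ lies.

\subsection{Strategy and discussion}
We encode all of $H^2(M,\Z)$ in one principal torus bundle, and look for a metric together with a connection of small curvature. Surgery in codimension at least three costs arbitrarily little, so this is a bordism problem. Stolz's theorems reduce it to sums of toric manifolds.

The closest earlier existence result is due to Botvinnik--Rosenberg (see \cite[Theorem 1.2]{BR}). For a single spin$^c$ structure of index zero on a simply connected non--spin manifold, they make the curvature term in the Lichnerowicz formula pointwise positive. We must treat all line bundles at once, compare the minimum of the scalar curvature with the maximum of the bundle curvature, and reach the exact constant at every class of nonzero index.

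For this we use toric \emph{orbifolds}, whose singularities are later removed by surgery. A toric manifold with a torus bundle determines a cycle in a space of flat connections, and its indices are linking numbers of this cycle with certain affine subspaces. A small sphere linking one subspace is realized by an orbifold whose local geometry is close to that of $(S^2)^n$, so it almost attains equality in \eqref{eqn:dirac}. A cycle with no linking can be filled by simplices, and each simplex gives an orbifold with scalar curvature to spare. This filling is the main step.

We use two further ideas from earlier work. Bordisms from toric spaces to weighted projective spaces come from \cite{GGK} (see \cite{Sarkar} for a version with truncated polytopes). The treatment of singular strata by surgery follows the equivariant bordism theorem of \cite{Hanke}.

\subsection{Organization}
Section \ref{sec:norms} sets up the bordism problem and \S\ref{sec:surgery} treats surgery. This already suffices for $S^2\times S^2$, which is the subject of \S\ref{sec:s2s2}. Toric orbifolds are introduced in \S\ref{sec:toric}, and \S\ref{sec:fill} contains the filling argument. The reduction to toric manifolds is in \S\ref{sec:reduction}. The remaining theorems are proved in \S\ref{sec:main}.

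\section{Norms and torus bundles}\label{sec:norms}
Fix a nonzero lattice $\Lambda$ with dual lattice $N$, and a norm $\|\cdot\|$ on $N_\R$ with dual norm $\|\cdot\|^*$ on $\Lambda_\R$. Fix also $w\in\Lambda$, either zero or primitive. Let $T=N_\R/N$.

A principal $T$--bundle has an associated line bundle $L_x$ for each $x\in\Lambda$. A connection has an $N_\R$--valued Chern form $\omega$, with $[x\circ\omega]=c_1(L_x)$. We set
\[ \|\omega\|_\infty=\sup\{\|\omega(e,e')\|: e,e'\text{ orthonormal}\}. \]
Every real 2--cycle $\Sigma$ satisfies
\begin{equation}\label{eqn:calibrate}
\Big\|\int_\Sigma\omega\Big\|\leq\|\omega\|_\infty\,\mathrm{Area}(\Sigma).
\end{equation}

All our orbifolds, including bordisms, are compact and effective, with singular set of codimension at least three. Bundles on them are orbifold bundles. A \emph{$w$--orbifold} is an oriented orbifold $X$ with a $T$--bundle and a spin structure on $TX\oplus L_w$. Let $\Omega^w_d$ and $\mathcal{O}^w_d$ be the bordism groups of closed $w$--manifolds and closed $w$--orbifolds of dimension $d$. For $c\in w+2\Lambda$, we write $\ind_X(c)$ for $\ind_X(c_1(L_c))$. This defines a homomorphism $\Omega_d^w\to\Z$.

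\begin{definition}
A closed $d$--orbifold with a $T$--bundle is \emph{good} if it has a metric and a connection with $\min\scal>2\pi d\,\|\omega\|_\infty$. A bordism class is \emph{good} if it has a good representative. A bordism class of manifolds is \emph{negligible} if, for each $\delta>0$, it has a representative with $\scal\geq1$ and $\|\omega\|_\infty\leq\delta$.
\end{definition}

A good orbifold can be rescaled so that
\begin{equation}\label{eqn:good}
\scal>2\pi d,\qquad\|\omega\|_\infty<1.
\end{equation}
Hence the good classes form a subgroup. So do the negligible classes. Negligible classes are good, and all their indices vanish by \eqref{eqn:dirac}.

\section{Surgery}\label{sec:surgery}

\begin{lemma}\label{lem:surgery}
Let $X$ be a closed orbifold with a $T$--bundle, a metric and a connection satisfying $\scal>\kappa>0$ and $\|\omega\|_\infty<1$. Let $X'$ be obtained by surgery along $S^p\times(D^q/\Gamma)$, where $q\geq3$ and $\Gamma\subset O(q)$ is finite, and suppose the bundle is extended over the trace. Then $X'$ has a metric and a connection satisfying the same inequalities. The metric is unchanged outside an arbitrarily small neighborhood of $S=S^p\times\{0\}$.
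\end{lemma}
\begin{proof}
We identify $S^p\times D^q$ with a geodesic tube using an orthonormal normal frame. Everything below is $\Gamma$--invariant.

For any $\delta>0$, there is a smooth $(1+\delta)$--Lipschitz map $X\to X$ that is radial in a thin tube around $S$, is the identity outside it, and collapses a thinner tube onto $S$. Pulling back by this map, we may assume that near $S$ the connection is pulled back from $S$. Extend the connection over the core $D^{p+1}$ of the handle, as a product near the boundary. Extend $g|_S$ to a metric $h$ on $D^{p+1}$ that is a product near the boundary and is so large elsewhere that $\|\omega\|_\infty<1$ on $D^{p+1}$.

The construction of \cite{GL} replaces a thin tube around $S$ by a hypersurface in $X\times\R$ with $\scal>\kappa$ (see \cite{BD,EF} for the lower bound $\kappa$). This hypersurface ends in a cylinder over the boundary of the $r$--tube around $S$, with $r$ as small as we like. Its projection to $X$ is 1--Lipschitz, so the pulled back connection has $\|\omega\|_\infty<1$.

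Join the metric on the boundary of the $r$--tube linearly to $g|_S+r^2g_{S^{q-1}}$. Along this path, as $r\to0$, the scalar curvature is $(q-1)(q-2)r^{-2}(1+o(1))$ and the projection to $S$ is $(1+o(1))$--Lipschitz. Traverse the path slowly on a long cylinder, with the connection pulled back from $S$. Then close up with $h+r^2g_{S^{q-1}}$ and the connection pulled back from $D^{p+1}$. Both inequalities hold for small $r$.
\end{proof}

\begin{lemma}\label{lem:smooth}
A class in $\Omega^w_d$ is good if its image in $\mathcal{O}^w_d$ is good.
\end{lemma}
\begin{proof}
Let $W$ be an orbifold bordism from a good orbifold $X$ to a manifold $Y$. If $W$ is singular, let $F$ be the set of points whose isotropy group has maximal order. Each component of $F$ is a compact manifold of codimension at least three, disjoint from $Y$, with boundary in $X$.

Choose a handle decomposition of $F$ relative to $\partial F$. Over each handle the normal bundle is trivial, with fiber $V/\Gamma$ and $\dim V\geq3$. So a regular neighborhood of $X\cup F$ is built from a collar of $X$ by attaching handles $D^j\times(D^k\times D(V))/\Gamma$. For $j\geq1$ this is a surgery as in Lemma \ref{lem:surgery}. For $j=0$ it adds a quotient of a round sphere with a flat bundle, which is good.

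The new boundary $X'$ of the neighborhood is therefore good. The complement of the neighborhood is a bordism from $X'$ to $Y$ with smaller maximal isotropy order. We conclude by induction.
\end{proof}

We also need the topological part of the bordism theorem (\cite{GL}; see \cite{EF} for general $B$).

\begin{theorem}\label{thm:bordism}
Let $B\to BSO$ be a fibration with $B$ simply connected and of finite type. Let $M$ be a closed $B$--manifold of dimension at least five such that $M\to B$ is 2--connected. Then $M$ is obtained from any nonempty $B$--bordant manifold by surgeries of codimension at least three, compatibly with the $B$--structures.
\end{theorem}

\section{Digression: The product of two 2--spheres}\label{sec:s2s2}
The following example shows in a simple case why orbifolds help.

\begin{proof}[Proof of Theorem \ref{thm:s2s2}]
Let $\theta$ be a connection form of period $2\pi$ on the circle bundle $\mathbb{RP}^3\to S^2$, with $d\theta$ the area form of the unit sphere. For a positive function $\varphi(\tau)$, the metric
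\[ \varphi^{-1}d\tau^2+\varphi\,\theta^2+\tau g_{S^2} \]
is K\"ahler, with K\"ahler form $d(\tau\theta)$ and scalar curvature $(2-(\tau\varphi)'')/\tau$. Take $\tau\varphi=\tau^2-\tau^3-sf(\tau)$, where $s\geq0$ and $f\geq0$ is smooth, convex, and zero exactly for $\tau\leq1-\delta$. Then $\scal\geq6$. Near $\tau=0$ the metric is a quotient of a Fubini--Study metric, with an orbifold point $\C^2/\{\pm1\}$.

Let $\tau_1\in(1-\delta,1]$ be the first positive zero of $\varphi$. The slope $\varphi'(\tau_1)$ equals $-1$ for $s=0$ and tends to $-\infty$ as $s\to\infty$. Choose $s$ so that it equals $-2$. The metric then closes up smoothly along a sphere $\Sigma$ of self--intersection $2$ and area $4\pi\tau_1$. We obtain an orbifold $Y$, on which the line bundle dual to $\Sigma$ has a connection with Chern form $d(\tau\theta)/(2\pi\tau_1)$.

Let $N=\Z^2$, with $2\pi\tau_1(1-\delta)$ times the $\ell^1$ norm. Use this line bundle in the first coordinate on $Y$, and in the second coordinate on a mirror copy $Y'$. Then $\|\omega\|_\infty<1$. By Lemma \ref{lem:surgery}, the connected sum at the two singular points has $\scal>6-\delta$ and $\|\omega\|_\infty<1$.

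This connected sum is the double of the disk bundle of Euler number two, which is $S^2\times S^2$. Its integral homology is generated by $\Sigma$ and the fiber $(\Sigma-\Sigma')/2$. So every nonzero integral class $a\Sigma+a'\Sigma'$ has $|a|+|a'|\geq1$, and \eqref{eqn:calibrate} gives $\stsys\geq4\pi(1-\delta)^2$. Now multiply the metric by $(6-\delta)/4$ and let $\delta\to0$.
\end{proof}

\section{Toric orbifolds}\label{sec:toric}
In \S\ref{sec:toric} and \S\ref{sec:fill} we assume $d=2n\geq6$.

\subsection{Labelled polytopes}
Let $E=\Z^n\oplus N$, with elements $v=(\bar v,\nu)$. Fix $\chi\in E^*\setminus2E^*$ with $\chi|_N=w$. Congruences in $E^*$ are always modulo $2$. A \emph{label} is a vector $v\in E$ such that $\bar v$ is primitive and $\chi(v)$ is odd.

A \emph{labelled polytope} is an oriented simple convex polytope $\Delta$ of dimension $n$ or $n+1$ with labels on its facets. In dimension $n+1$, some pairwise disjoint facets are left unlabelled and called \emph{free}. We require that whenever labelled facets have a common point, their vectors $\bar v$ are linearly independent.

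We use the standard quotient construction (see \cite{DJ,HM}). Let the labelled facets be given by affine inequalities $f_1,\dots,f_r\geq0$, with labels $v_i=(\bar v_i,\nu_i)$. Put
\[ Z=\{(p,y)\in\Delta\times\C^r:|y_i|^2=f_i(p)\},\qquad H=\ker(T^r\to T^n),\qquad X(\Delta)=Z/H, \]
where $T^r=\R^r/\Z^r$ and the homomorphism is defined by the $\bar v_i$. The group $H$ acts with finite stabilizers. Since the $\bar v_i$ are primitive, it acts freely where at most one $y_i$ vanishes. Thus $X(\Delta)$ is an orbifold of dimension $n+\dim\Delta$, singular in codimension at least four. We orient it by its dense open subset $\mathrm{int}(\Delta)\times T^n$.

The $\nu_i$ define a homomorphism $H\to T$, hence a $T$--bundle on $X(\Delta)$. Stably, $TX(\Delta)\oplus L_w$ is associated with a complex representation of $H$ whose determinant is the character $(1+w(\nu_i))_i$. On $H$ this character equals $(1+\chi(v_i))_i$. Its square root $((1+\chi(v_i))/2)_i$ makes $X(\Delta)$ a $w$--orbifold. Two properties follow from the construction.
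\begin{enumerate}
\item[(P1)] If $\dim\Delta=n+1$, then the boundary of $X(\Delta)$ is the disjoint union of the $X(\Delta')$ over the free facets $\Delta'$, with their induced labels and orientations.
\item[(P2)] Let $\gamma$ be an automorphism of $E$ of determinant one that fixes $N$ pointwise and satisfies $\chi\circ\gamma\equiv\chi$. Applying $\gamma$ to all labels does not change $X(\Delta)$.
\end{enumerate}
For (P2), note that $H$, the homomorphism $H\to T$, and the square root on $H$ are all unchanged.

Now let $\dim\Delta=n$. The triangulation dual to $\partial\Delta$ gives an oriented simplicial $(n-1)$--cycle $\zeta(\Delta)$ whose vertices are labels. For $z\equiv\chi$, consider the maps $\partial\Delta\to(\R^n)^*$ that send each facet, with label $v$, into the hyperplane $\{\lambda:\lambda(\bar v)=z(v)\}$. They form a nonempty convex set, and they miss the origin because $z(v)$ is odd. Let $m_\Delta(z)$ be their winding number about the origin. It is nonzero for only finitely many $z$ with given restriction to $N$, since the corresponding maps are lattice translates of one another.

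A \emph{toric manifold} will mean a smooth projective toric variety, with either orientation.

\begin{lemma}\label{lem:index}
Every toric $w$--manifold $X$ of dimension $2n$ is of the form $X(\Delta)$. For $c\in w+2\Lambda$,
\[ \ind_X(c)=\pm\sum_{z\equiv\chi,\ z|_N=c}m_\Delta(z), \]
with a sign depending only on $n$.
\end{lemma}
\begin{proof}
We have $X=Z/H$, where $\Delta$ is a moment polytope with inward normals $\bar v_i$ and $H$ is a subtorus of $T^r$. The $T$--bundle comes from a homomorphism $H\to T$, and an extension to $T^r$ gives the $\nu_i$. Since $TX\oplus L_w$ is spin, some $\chi'\in E^*$ extending $w$ is odd on all the $v_i$. After an automorphism of $E$ of determinant one fixing $N$, we have $\chi'\equiv\chi$: change the splitting of $E$ if $w$ is primitive, and use $SL_n(\Z)$ if $w=0$. The spin structure is unique, as $X$ is simply connected.

Let $D_i$ be the toric divisors. Choose $z_0\equiv\chi$ extending $c$, and write $z_0(v_i)=2k_i+1$. Up to a universal sign, $\ind_X(c)$ is the holomorphic Euler characteristic of $\sum k_iD_i$. By \cite{KT} (see also \cite{HM}), this is the sum, over $u\in(\Z^n)^*$, of the winding numbers about $u$ of a map sending the $i$--th facet of $\Delta$ into $\{\lambda(\bar v_i)=-k_i-\frac12\}$. The term for $u$ is $(-1)^nm_\Delta(z_0+2u)$.
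\end{proof}

\subsection{Small simplices}

\begin{definition}
Let $t=(u_0,\dots,u_n)$ be a simplex of labels. If the $\bar u_i$ span $\R^n$, normalize the relation $\sum a_i\bar u_i=0$ so that the second largest of the $|a_i|$ is $1$, and put $\ell=\sum a_iu_i\in N_\R$. We call $t$ \emph{small} if $\|\ell\|<1/(2n)$, or if the $\bar u_i$ do not span $\R^n$.
\end{definition}

\begin{lemma}\label{lem:small}
Let $\Delta_j$ be finitely many labelled $n$--polytopes. If $\sum\zeta(\Delta_j)$ is an integer combination of boundaries of small simplices, then $\sum[X(\Delta_j)]\in\mathcal{O}^w_{2n}$ is good.
\end{lemma}
\begin{proof}
Only finitely many labels are involved. Choose a label $v_*$ such that $\bar v_*$ lies in no proper subspace spanned by their projections to $\R^n$. We define a homomorphism $\Phi$ from $(n-1)$--chains on these labels to $\mathcal{O}^w_{2n}$. If $\bar v_1,\dots,\bar v_n$ are independent, $\Phi(v_1,\dots,v_n)$ is the class given by the $n$--simplex with facets labelled $v_*,v_1,\dots,v_n$, oriented by this order. Otherwise it is zero.

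Label the sides of $\Delta_j\times[0,1]$ as in $\Delta_j$, label the bottom by $v_*$, and truncate the bottom vertices. Leave the top and the new facets free. By (P1), $[X(\Delta_j)]=\pm\Phi(\zeta(\Delta_j))$ with a universal sign. So it suffices to show that $\Phi(\partial t)$ is good when $t$ is small.

If the $\bar u_i$ do not span, then $\Phi(\partial t)=0$. Otherwise, order them so that $a_i\neq0$ exactly for $i\leq k$, and $|a_0|\geq|a_1|=1$. Label the facets of an $(n+1)$--simplex by $v_*,u_0,\dots,u_n$. Truncate the face where $u_0,\dots,u_k$ meet, and the $k+1$ vertices outside that face. With the new facets free, this is a labelled polytope. By (P1),
\[ \Phi(\partial t)=\pm[X],\qquad X=X(\Delta^k\times\Delta^{n-k})=(S^{2k+1}\times S^{2(n-k)+1})/H. \]
The Lie algebra of $H$ has a basis $\xi,\xi'$. Here $\xi=(a_0,\dots,a_k)$ acts only on the first factor and maps to $\ell\in N_\R$. By the choice of $v_*$, the field $\xi'$ has no zeros on the second factor.

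Give the second factor the round metric of large radius $R$. Realize the first as the ellipsoid
\[ \sum_{i=0}^k|y_i|^2/R_i^2=1,\qquad R_i=\max\{1,|a_i|^{-1/2}\}. \]
The product has nonnegative sectional curvature. Since $R_0=R_1=1\leq R_i$, the second fundamental form of the ellipsoid is at least $|dy_0|^2+|dy_1|^2$. At each point, the subspace $\C^2\times\{0\}$ contains a 2--plane tangent to the ellipsoid and orthogonal to $\xi$, and this plane has curvature at least $1$. It is within $O(1/R)$ of a plane orthogonal to the $H$--orbit, because the second component of $\xi'$ has length of order $R$ and the first is bounded. O'Neill's formula gives $\scal\geq2-O(1/R)$ on $X$.

On the ellipsoid, the smooth invariant form
\[ \theta=\frac1{2\pi}\sum_{i=0}^k\frac{|y_i|^2}{a_iR_i^2}\,d\arg y_i \]
satisfies $\theta(\xi)=1$. As $|a_i|R_i^2\geq1$, the comass of $d\theta$ is at most $1/\pi$. Let $\theta'$ be an invariant 1--form on the second factor, independent of $R$, with $\theta'(\xi')=1$. Then $(\theta-\theta(\xi')\theta')\xi+\theta'\xi'$ is an $H$--connection, and the induced $T$--connection has $\|\omega\|_\infty\leq\|\ell\|/\pi+O(1/R)$. Since $2\pi d\cdot\|\ell\|/\pi=4n\|\ell\|<2$, the orbifold $X$ is good.
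\end{proof}

\section{Filling cycles of labels}\label{sec:fill}
The goal of this section is the following result.

\begin{proposition}\label{prop:toric}
Let $X$ be a disjoint union of toric $w$--manifolds of dimension $2n\geq6$. If $\ind_X(c)=0$ for all $c\in w+2\Lambda$ with $\|c\|^*\leq1$, then $[X]\in\Omega^w_{2n}$ is good.
\end{proposition}

Let $\cS$ be the affine space of linear maps $\sigma:E_\R\to N_\R$ that restrict to the identity on $N$. Put $\eta=1/(22n^2)$. For each label $v$, define the convex open set
\[ U_v=\{\sigma\in\cS:\|\sigma v\|<\eta\}. \]
Let $U=\bigcup U_v$ and let $\cN$ be the nerve of this cover. Its simplices are the finite sets $s$ of labels for which $U_s=\bigcap_{v\in s}U_v$ is nonempty, and $\cN\simeq U$. Let $\cN'\subset\cN$ consist of the simplices in which any $n$ or fewer of the vectors $\bar v$ are independent.

For a labelled $n$--polytope $\Delta$, the cycle $\zeta(\Delta)$ lies in $\cN'$. Under $\cN\simeq U$, it corresponds to any map $\phi_\Delta:\partial\Delta\to U$ that sends each facet, with label $v$, into $\{\sigma:\sigma v=0\}$.

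\subsection{Cycles that bound in \texorpdfstring{$U$}{U}}

\begin{lemma}\label{lem:nerve}
The inclusion $\cN'\subset\cN$ induces an isomorphism on homology.
\end{lemma}
\begin{proof}
Let $\sigma\in U_v$, and choose an integer functional $f$ with $f(\bar v)=1$. The $y\in\Z^n\cap\ker f$ for which $\sigma y$ is within a given distance of $N$ form a relatively dense subset of $\ker f$, by compactness of $T$. For such $y$ and suitable $\nu\in N$, the label $u=v+2(y+\nu)$ has $\sigma\in U_u$. So the vectors $\bar u$ with $\sigma\in U_u$ lie in no finite union of proper subspaces.

It follows that, in either $\cN$ or $\cN'$, the subcomplex $\{s:\sigma\in U_s\}$ is acyclic, since each of its finite subcomplexes can be coned off. Thus in either case the sheaves $\bigoplus_{\dim s=j}\Z_{U_s}$, extended by zero, form a resolution of $\Z_U$. Each $U_s$ is an open cell of dimension $\dim\cS$. Taking cohomology with compact supports identifies both $H_j(\cN')$ and $H_j(\cN)$ with $H_c^{\dim\cS-j}(U)$, compatibly with the inclusion.
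\end{proof}

An $n$--simplex of $\cN'$ satisfies $\|\ell\|<\eta\sum|a_i|$. It can still fail to be small if one weight is much larger than the others. The next lemma repairs this.

\begin{lemma}\label{lem:balance}
If $s=(v_0,\dots,v_n)$ is a simplex of $\cN'$, then $\partial s$ is an integer combination of boundaries of small simplices.
\end{lemma}
\begin{proof}
Choose a rational $\sigma\in U_s$ and an even integer $\rho>0$ with $\rho\,\sigma(\Z^n)\subset2N$. If $y\in\Z^n$ and $\bar v_i+\rho y$ is primitive, then $u=v_i+\rho(y-\sigma y)$ is a label with $\sigma u=\sigma v_i$.

Write $\sum b_i\bar v_i=0$, with all $b_i\neq0$. The set
\[ \Pi=\{\lambda\in(\R^n)^*:\mathrm{sgn}(b_i)\lambda(\bar v_i)\leq1\text{ for all }i\} \]
is an $n$--simplex. Choose a linear functional $\mu$ that is injective on $\Z^n$ and has $|\mu(\bar v_i)|\leq1$ for all $i$. Consider the seminorms $q_\lambda=\max\{|\lambda|,|\mu|\}$. For each label $u$ with $\sigma\in U_u$, put
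\[ W_u=\{\lambda\in\Pi:\tfrac12<q_\lambda(\bar u)<5\}. \]

These open sets cover $\Pi$. Indeed, for $\lambda\in\Pi$ the relation shows that $\mathrm{sgn}(b_i)\lambda(\bar v_i)\in[0,1]$ for some $i$, so $q_\lambda(\bar v_i)\leq1$. Proposition \ref{prop:arith} then gives a primitive vector $\bar u=\bar v_i+\rho y$ with $1\leq q_\lambda(\bar u)\leq4$.

The $i$--th facet of $\Pi$ lies in $W_{v_i}$. Choose a subordinate partition of unity that on $\partial\Pi$ involves only the $v_i$, each supported near its own facet. It maps $\Pi$ to the nerve of $\{W_u\}$, and it maps $\partial\Pi$ to $\partial s$ with degree $\pm1$. So $\partial s$ bounds in this nerve.

It remains to see that each $n$--simplex $(u_0,\dots,u_n)$ of this nerve is small. Suppose the $\bar u_i$ span, and let $\sum a_i\bar u_i=0$ be the normalized relation, with $|a_0|$ largest. At a point $\lambda\in\bigcap W_{u_i}$,
\[ \tfrac12|a_0|<q_\lambda(a_0\bar u_0)\leq\sum_{i\geq1}|a_i|\,q_\lambda(\bar u_i)<5n. \]
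Hence $\sum|a_i|<11n$, and $\|\ell\|=\|\sum a_i\sigma u_i\|<11n\eta=1/(2n)$.
\end{proof}

\subsection{The complement of \texorpdfstring{$U$}{U}}
Let $z\in E^*$ be primitive, with $c=z|_N\neq0$. The functional $F_z(\sigma)=z-c\circ\sigma$ vanishes on $N$, so it defines a surjective affine map $F_z:\cS\to(\R^n)^*$. Let $A_z=F_z^{-1}(0)$, an affine subspace of codimension $n$. Put
\[ \cZ=\{z\in E^*\text{ primitive}:z\equiv\chi,\ 0<\|z|_N\|^*\leq1/\eta\}. \]
The family $\{A_z\}_{z\in\cZ}$ is locally finite. Two members with $z'\neq\pm z$ are disjoint or meet in codimension $2n$.

For $z\in\cZ$, the subspace $A_z$ is disjoint from $U$, since $\sigma\in A_z\cap U_v$ would give $1\leq|z(v)|=|c(\sigma v)|<1$. The linking number of $\phi_\Delta$ with $A_z$ is the winding number of $F_z\circ\phi_\Delta$, which is $m_\Delta(z)$.

We will use coordinates adapted to a primitive $z$ with $c=z|_N\neq0$. Changing the splitting of $E$ alters the entries of $z|_{\Z^n}$ by arbitrary elements of $c(N)$, so we can make $z|_{\Z^n}$ primitive. Hence some complement of $N$ has a positively oriented basis $e_1,\dots,e_n$ with $z(e_1)=1$ and $z(e_j)=0$ for $j\geq2$. In such an \emph{adapted basis},
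\[ A_z=\{\sigma:c(\sigma e_1)=1,\ \sigma e_j\in\ker c\text{ for }j\geq2\}. \]
Fix one for each $z$. Call $\sigma\in A_z$ \emph{generic} if each of $\sigma e_2$ and $\sigma e_3$ generates a dense subgroup of the torus $\ker c/(N\cap\ker c)$. The other points lie in countably many hyperplanes of $A_z$. A generic $\sigma$ has the following properties.
\begin{enumerate}
\item[(G1)] Let $\delta>0$, $j\in\{2,3\}$, $v\in E$ and $\xi\in N_\R$, with $c(\xi)=z(v)$. We can achieve $\|\sigma v-\xi\|<\delta$ by adding to $v$ a vector $2(ke_j+\nu)$, where $\nu\in N\cap\ker c$ and $|k|$ is bounded in terms of $\sigma$ and $\delta$.
\item[(G2)] The point $\sigma$ lies on no $A_{z'}$ with $z'\neq\pm z$.
\end{enumerate}
The first follows from density and compactness of the torus. For the second, $z'=c'\circ\sigma$ gives $c'(\sigma e_2)\in\Z$. Then $c'$ vanishes on $\ker c$, so $z'$ is proportional to $z$.

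\begin{lemma}\label{lem:link}
An $(n-1)$--cycle in $U$ bounds in $U$ if its linking number with $A_z$ vanishes for every $z\in\cZ$.
\end{lemma}
\begin{proof}
Let $A=\bigcup_{z\in\cZ}A_z$. We first show that $\cS\setminus(U\cup A)$ lies in a countable union of affine subspaces of codimension greater than $n$.

Suppose $\sigma$ is a generic point of some $A_z$ with $z\notin\cZ$, and use the adapted basis. If $z\equiv\chi$, then $\|c\|^*>1/\eta$. In this case take $v=e_1+e_2$, and take $\xi$ with $c(\xi)=1$ and $\|\xi\|<\eta$. If $z\not\equiv\chi$, then $\chi$ is odd somewhere on $\ker z$. In this case take $\xi=0$, and take $v\in\ker z$ with second coordinate $1$ and $\chi(v)$ odd. Either way, (G1) with $j=3$ produces a label $v$ with $\sigma\in U_v$; it remains a label because its second coordinate is $1$. The non--generic points of $A_z$ lie in countably many subspaces of codimension $n+1$.

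Now suppose $\sigma$ lies on no $A_z$ at all, and use the standard basis of $\Z^n$. For $i\in\{1,2\}$, there is a label with $i$--th coordinate $1$. It remains a label after adding any element of $2E_i$, where $E_i=N+\sum_{j\neq i}\Z e_j$. So if $\sigma\notin U$, then neither $\sigma(E_1)$ nor $\sigma(E_2)$ is dense. This means that there are nonzero $x_1,x_2\in\Lambda$ with $x_i(\sigma e_j)\in\Z$ for $j\neq i$. If they had a common nonzero multiple $x$, then $x\circ\sigma$ would be integral, and $\sigma$ would lie on some $A_z$. So they are independent, and $\sigma$ lies in one of countably many subspaces of codimension $2n-2>n$. This proves the claim.

The subspaces forming $A$ meet each other in codimension at least $n\geq 3$ within $A$. By Alexander duality, $H_{n-1}(\cS\setminus A)$ is therefore detected by the linking numbers. So our cycle, taken piecewise linear, bounds a piecewise linear $n$--chain in $\cS\setminus A$. Almost every small translate of this chain misses the countably many subspaces above, and hence lies in $U$. Its boundary is homologous in $U$ to the given cycle.
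\end{proof}

\subsection{Almost extremal orbifolds}
We now realize a small sphere linking $A_z$. This is where the sharp constant enters.

\begin{lemma}\label{lem:cube}
There are labelled $n$--cubes $Q_z$, for $z\in\cZ$, such that
\begin{enumerate}
\item $m_{Q_z}(z)=1$, and $m_{Q_z}(z')=0$ for $z'\in\cZ\setminus\{\pm z\}$;
\item the $w$--orbifold $X(Q_z)$ depends only on $c=z|_N$;
\item $X(Q_z)$ is good if $\|c\|^*>1$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $z,z'\in\cZ$ have the same restriction to $N$, their adapted bases define an automorphism $\gamma$ as in (P2) with $z'\circ\gamma=z$. This automorphism preserves $\cZ$, and $m_{\gamma\Delta}(z'')=m_\Delta(z''\circ\gamma)$. So it suffices to prove (1) and (3) for one $z$ over each $c$, and to put $Q_{z'}=\gamma Q_z$.

Use the adapted basis. Fix a generic $\sigma\in A_z$, and fix $\xi\in N_\R$ with $c(\xi)=1$ and $\|\xi\|=1/\|c\|^*$. Given $\delta>0$ and a large integer $R$, there are labels $v_i^\pm$, $1\leq i\leq n$, with
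\[ z(v_i^\pm)=\pm1,\qquad\|\sigma v_i^\pm\mp\xi\|<\delta,\qquad\bar v_i^\pm=Re_i+O(1), \]
where $O(1)$ is independent of $R$. To find them, first meet the first and third conditions with a vector whose second coordinate is $1$ if $i\neq2$, and whose third coordinate is $1$ if $i=2$. Then apply (G1), with $j=3$ and $j=2$ respectively. Let $Q_z$ be the cube whose $i$--th pair of opposite facets is labelled $v_i^\pm$.

The map $\phi_{Q_z}$ sends each vertex to the unique $\sigma'\in\cS$ killing the $n$ labels at that vertex. For these labels, $(\sigma'-\sigma)\bar v=-\sigma v$ is bounded, so $\sigma'=\sigma+O(1/R)$. Extending barycentrically, we may take the whole image of $\phi_{Q_z}$ within $O(1/R)$ of $\sigma$. By (G2) and local finiteness, $m_{Q_z}(z')=0$ for $z'\neq\pm z$ when $R$ is large. Also, $RF_z\circ\phi_{Q_z}$ converges to a parametrization of $\partial[-1,1]^n$. So $m_{Q_z}(z)=1$ for a suitable orientation, which proves (1).

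We have $X(Q_z)=(S^3)^n/H$, and the Lie algebra of $H$ is
\[ \mathfrak h=\Big\{(t_i^\pm)\in\R^{2n}:\sum_{i,\pm}t_i^\pm\bar v_i^\pm=0\Big\}. \]
It maps to $N_\R$ by $t\mapsto\sum t_i^\pm v_i^\pm=\sum t_i^\pm\sigma v_i^\pm$. Use the quotient of the product of unit spheres, and the connection orthogonal to the orbits. Regarded on $(S^3)^n$, the scalar curvature and the Chern form depend continuously on $\mathfrak h$ and on the map $\mathfrak h\to N_\R$, as long as the action is locally free.

As $R\to\infty$ and then $\delta\to0$, these data converge to the Hopf algebra $\{t_i^-=-t_i^+\}$ and the map $t\mapsto2\xi\sum t_i^+$. The limiting quotient is a product of $n$ spheres of area $\pi$, with $\scal=8n$. Its Chern form is $2\xi/\pi$ times a signed sum of their area forms. So in the limit $2\pi d\,\|\omega\|_\infty=8n/\|c\|^*$, and (3) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:toric}]
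Write $X=\bigsqcup X(\Delta_j)$, and set
\[ m(z)=\sum_jm_{\Delta_j}(z),\qquad J(c)=\sum_{z\in\cZ,\ z|_N=c}m(z). \]
Each $z\equiv\chi$ is a positive odd multiple of a unique primitive $z'\equiv\chi$, and $m(z)=m(z')$. For $c\in w+2\Lambda$ with $0<\|c\|^*\leq1$, Lemma \ref{lem:index} therefore gives
\[ 0=\pm\ind_X(c)=J(c)+J(c/3)+J(c/5)+\cdots, \]
where $J$ is zero off $w+2\Lambda$. By induction on the divisibility of $c$, we get $J(c)=0$ whenever $\|c\|^*\leq1$.

Order $\Lambda$ lexicographically, and let $\cZ_+=\{z\in\cZ:z|_N>0\}$. By Lemma \ref{lem:cube}(1), the cycle
\[ \sum_j\zeta(\Delta_j)-\sum_{z\in\cZ_+}m(z)\,\zeta(Q_z) \]
has zero linking number with every $A_z$, $z\in\cZ$. By Lemmas \ref{lem:link} and \ref{lem:nerve}, it bounds in $\cN'$. By Lemmas \ref{lem:balance} and \ref{lem:small}, the class
\[ [X]-\sum_{c>0}J(c)[X_c]\in\mathcal{O}^w_{2n} \]
is good, where $X_c=X(Q_z)$ for any $z\in\cZ$ over $c$. Only terms with $\|c\|^*>1$ occur, and these are good by Lemma \ref{lem:cube}(3). So $[X]$ is good in $\mathcal{O}^w_{2n}$, and Lemma \ref{lem:smooth} completes the proof.
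\end{proof}

\section{Reduction to toric manifolds}\label{sec:reduction}
We use two theorems of Stolz.
\begin{enumerate}
\item[(S1)] A spin bordism class with vanishing $\alpha$--invariant is zero or contains a manifold of positive scalar curvature \cite{Stolz92}.
\item[(S2)] For any space $K$, each class in the kernel of $\Omega^{\mathrm{spin}}_*(K)\to ko_*(K)$ has an odd multiple represented by an $\HP^2$--bundle with isometric structure group, whose map to $K$ factors through the base \cite[Theorem B]{Stolz94}.
\end{enumerate}
A spin$^c$ manifold is a $w$--manifold for $\Lambda=\Z$ and $w=1$.

\begin{lemma}\label{lem:spinc}
The group $\Omega_*^{\mathrm{spin}^c}$ is generated by toric manifolds and negligible classes.
\end{lemma}
\begin{proof}
For a spin$^c$ manifold $Y$ with determinant class $y$, let $P_Y(t)=\ind_Y(ty)$. This polynomial is multiplicative under products and is integral at odd integers. It vanishes if $\dim Y$ is odd. If $\dim Y=2k$, it has degree at most $k$, and $P_Y(-t)=(-1)^kP_Y(t)$.

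We first reduce to $P_Y=0$. Let the leading term be $a(t/2)^j/j!$, where $j\equiv k\bmod2$. Then $a=\sum_i(-1)^i\binom jiP_Y(t-2i)$ for every $t$, so $a\in\Z$. If $j$ is odd, take $t=j$ and pair $i$ with $j-i$ to see that $a$ is even.

Let $h$ denote the hyperplane class. For even $j$, the manifold $(\CP^j,h)$ has $a=1$. For odd $j$, the manifolds $(\CP^j,2h)$ and $(\CP^1,2h)\times(\CP^{j-1},h)$ have $a=2^j$ and $a=2j$, whose greatest common divisor is $2$. Finally, the class $(\CP^2,3h)-9(\CP^2,h)$ has $P=1$, so multiplying by it raises the dimension by four without changing $P$. Thus we can lower the degree of $P_Y$ by subtracting products of projective spaces, until $P_Y=0$.

Assume $P_Y=0$. It suffices to show that an odd multiple of $[Y]$ is negligible, and that $2^i[Y]$ is negligible for some $i$.

After inverting $2$, spin$^c$ bordism is a free module over spin bordism on the manifolds $Y_j=\CP^j$, with class $h$ or $2h$ according to the parity of $j$. So $2^i[Y]=\sum[V_j\times Y_j]$ for some $i$ and some spin manifolds $V_j$. Since $\deg P_{Y_j}=j$, each $V_j$ has zero $\hat A$--genus, and (S1) applies to $2[V_j]$. Enlarging the factors $Y_j$ shows that $2^{i+1}[Y]$ is negligible.

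By the Pontryagin--Thom construction, $[Y]$ is the zero set of a section of a line bundle $L$ over a null--bordant spin manifold $V$. The condition $P_Y=0$ implies $\int_Vc_1(L)^j\Ahat(V)=0$ for all $j\geq1$. So the image of $[V,L]$ in $\widetilde{ko}_*(\CP^\infty)$ vanishes rationally. This group is torsion--free. Indeed, each quotient $\CP^{2j}/\CP^{2j-2}$ is stably a suspension of $\CP^2$, and $\widetilde{ko}_*(\CP^2)\cong ku_{*-2}$ is free and concentrated in even degrees.

Hence (S2) applies to $[V,L]$. Taking a section pulled back from the base, we see that an odd multiple of $[Y]$ is represented by an $\HP^2$--bundle whose determinant line bundle comes from the base. Enlarging the base shows that this multiple is negligible.
\end{proof}

\begin{proposition}\label{prop:reduction}
Let $X$ be a closed $w$--manifold. If $w=0$, assume that $X$ admits positive scalar curvature. Then $[X]\in\Omega_d^w$ is a sum of toric manifolds and a negligible class.
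\end{proposition}
\begin{proof}
Let $b$ be the rank of $\Lambda$. If $w$ is primitive, then $\Omega^w_*=\Omega_*^{\mathrm{spin}^c}((\CP^\infty)^{b-1})$. This is a free $\Omega_*^{\mathrm{spin}^c}$--module on products of projective spaces. Multiplication by such a product preserves toric manifolds and negligible classes, so Lemma \ref{lem:spinc} gives the claim.

Let $w=0$. Choose a basis $x_1,\dots,x_b$ of $\Lambda$ and write $T=T'\times S^1$. Forgetting $L=L_{x_b}$, and taking the zero set of a section of $L$, gives the Pontryagin--Thom isomorphism
\[ \Omega_d^{\mathrm{spin}}(BT)\cong\Omega_d^{\mathrm{spin}}(BT')\oplus\Omega_{d-2}^{x_b}. \]
The class $(0,[Y])$ is represented by the sphere bundle $S(L\oplus\R)\to Y$, with last line bundle dual to the section of north poles.

If $Y$ is toric, so is this sphere bundle. If $[Y]$ is negligible, so is its class. To see this, first give the fiber a large radius, so that its equivariant degree one line bundle has small curvature. Then choose $Y$ with $\scal\geq1$ and bundle curvature so small that the associated metric and connection are almost products, as far as their curvatures are concerned.

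By the primitive case and induction on $b$, we are left with $X$ carrying the trivial bundle. This class is negligible because $X$ admits positive scalar curvature.
\end{proof}

\section{Stable norms in positive scalar curvature}\label{sec:main}

\subsection{Realizing a norm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Necessity follows from \eqref{eqn:dirac}. For sufficiency we may assume $b_2(M)>0$. After rescaling, and shrinking the norm slightly, it suffices to prove the following: if $\|c\|^*>1$ for all $c\in\cI(M)$, then $\|\cdot\|$ is a limit of stable norms of metrics with $\scal>2\pi d$.

Take $\Lambda=H^2(M,\Z)$, so that $N_\R=H_2(M,\R)$. Give $M$ the $T$--bundle with $c_1(L_x)=x$. We first find a 2--connected map $M\to B$ such that $M$ is $B$--bordant to a good manifold.

Suppose $M$ is spin$^c$. Let $w$ be an integral lift of $w_2(M)$ that is zero or primitive. Let $B$ be the homotopy fiber of $w_2+w:BSO\times BT\to K(\Z/2,2)$, so that $B$--manifolds are $w$--manifolds. Since $\pi_1(B)=0$ and $\pi_2(B)=N$, the map $M\to B$ is 2--connected. By Proposition \ref{prop:reduction}, $[M]$ is the sum of a negligible class and a union $X$ of toric manifolds. If $d$ is odd, $X$ is empty. If $d$ is even, $X$ has the same indices as $M$, so $[X]$ is good by Proposition \ref{prop:toric}. Thus $[M]$ is good.

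Suppose $M$ is not spin$^c$. Then $w_2(M)$ is nonzero on the torsion subgroup of $H_2(M,\Z)=\pi_2(M)$, so $M\to B=BSO\times BT$ is 2--connected. The group $\Omega^{SO}_d(BT)$ is generated by products $V\times Y$, where $Y$ is a product of projective spaces and the bundle comes from $Y$. If $\dim V>0$, then $V$ is null--bordant or bordant to a manifold of positive scalar curvature \cite{GL}, so the product is negligible. If $\dim V=0$, a spin$^c$ structure makes $Y$ a $w'$--manifold for the lattice $\Lambda\oplus\Z$ and $w'=(0,1)$. Use the norm $\|(\xi,s)\|=\|\xi\|+|s|/2$. Every element of $w'+2(\Lambda\oplus\Z)$ has dual norm at least $2$, so $[Y]$ is good by Proposition \ref{prop:toric}. Forgetting the extra line bundle, we again find that $[M]$ is good.

In either case, let $X_0$ be a $B$--manifold bordant to $M$ and satisfying \eqref{eqn:good}. Fix $\delta>0$. Choose finitely many nonzero $\ell_j\in2N$ such that the convex hull of the vectors $\pm\ell_j/\|\ell_j\|$ contains the ball of radius $1/(1+\delta)$. For each $j$, add to $X_0$ a copy of $S^2\times S^{d-2}$, with the bundle of class $\ell_j$ pulled back from $S^2$. This copy bounds $S^2\times D^{d-1}$ as a $B$--manifold. It satisfies \eqref{eqn:good} if $S^2$ is round of area $(1+\delta)\|\ell_j\|$ and $S^{d-2}$ is small.

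By Theorem \ref{thm:bordism} and Lemma \ref{lem:surgery}, surgery on this union gives a metric $g$ and a connection on $M$ satisfying \eqref{eqn:good}. By \eqref{eqn:calibrate}, $\|\cdot\|\leq\|\cdot\|_g$. The surgeries have codimension at least three, so the added 2--spheres miss each of them after an arbitrarily small perturbation. They survive as spheres in $M$ of area at most $(1+2\delta)\|\ell_j\|$ on which the bundle has class $\ell_j$. They therefore represent $\ell_j\in H_2(M,\R)$. Hence
\[ \|\cdot\|\leq\|\cdot\|_g\leq(1+\delta)(1+2\delta)\|\cdot\|, \]
as required.
\end{proof}

\subsection{Optimal constants}

\begin{proof}[Proof of Theorem \ref{thm:const}]
The formulas follow from Theorem \ref{thm:main} by scaling, since $\lambda_1$ is continuous in the norm. A nonzero polynomial cannot vanish on a coset of $2H^2(M,\Z)$. So $\cI(M)$ is nonempty exactly when $M$ is spin$^c$ and $\ind_M\not\equiv0$. If $\cI(M)$ is empty, then $\mathfrak s(M)=\infty$.

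Otherwise we argue as in \cite{Stryker,Tsiamis}. Let $b=b_2(M)$ and normalize $\lambda_1=1$. By lattice transference (see \cite[\S2.3]{Stryker}), there are independent integral classes $x_1,\dots,x_b$ with $\|x_i\|^*\leq C_b$. Reducing modulo the $2x_i$ gives an integral lift $c_0$ of $w_2(M)$ with $\|c_0\|^*\leq bC_b$. Since $\ind_M$ has degree at most $d/2$, it is nonzero at some $c_0+2\sum k_ix_i$ with integers $0\leq k_i\leq d/2$. This bounds $\inf_{c\in\cI(M)}\|c\|^*$ independently of the norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:s2n}]
In the standard basis of $H^2((S^2)^n,\Z)$, we have $\ind(2x)=x_1\cdots x_n$. Give homology the $\ell^\infty$ norm. Then $\lambda_1=1$, and every element of $\cI((S^2)^n)$ has $\ell^1$ norm at least $2n$. Theorem \ref{thm:const} gives $\mathfrak s((S^2)^n)\geq8\pi n^2$. Rescaling to $\scal\geq2n$ gives the result.
\end{proof}

\section{Appendix: An arithmetic fact}

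\begin{proposition}\label{prop:arith}
Let $n\geq3$. Let $\lambda,\mu$ be linear functionals on $\R^n$, with $\mu$ injective on $\Z^n$, and put $q=\max\{|\lambda|,|\mu|\}$. Let $v\in\Z^n$ be primitive with $q(v)\leq1$, and let $\rho$ be a positive integer. Then there is a primitive $u\in v+\rho\Z^n$ with $1\leq q(u)\leq4$.
\end{proposition}
\begin{proof}
Let $R$ be a large integer. The map $(\lambda,\mu)$ sends the more than $R^3$ points of $\{0,\dots,R\}^n$ into a square of side $O(R)$. By the pigeonhole principle, there is $y\in\Z^n$ with entries bounded by $R$ and $0<q(y)=O(R^{-1/2})$. For large $R$ we have $q(y)<q(v)$, so $y$ is not parallel to the primitive vector $v$.

The integers $j$ with $2\leq j\rho\,q(y)\leq3$ form an interval containing $L\geq c\sqrt R$ integers, where $c>0$ is independent of $R$. Each of them satisfies $1\leq q(v+j\rho y)\leq4$.

A prime dividing $v+j\rho y$ must divide the greatest common divisor $m$ of the $2\times2$ minors of $(v,y)$, and $0<m=O(R)$. Since $v$ is primitive, each prime excludes at most one residue class of $j$. Let $k$ be the number of distinct prime factors of $m$. By inclusion--exclusion, the number of $j$ in our interval for which $v+j\rho y$ is primitive is at least
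\[ L\prod_{p\mid m}(1-1/p)-2^k\geq2^{-k}(L-4^k). \]
The divisor bound gives $4^k=R^{o(1)}$, so this is positive for large $R$.
\end{proof}

\begin{thebibliography}{GGK96}

\bibitem[BBN10]{BBN} H. Bray, S. Brendle and A. Neves, \emph{Rigidity of area-minimizing two-spheres in three-manifolds}, Comm. Anal. Geom. \textbf{18} (2010).

\bibitem[BD03]{BD} C. B\"ar and M. Dahl, \emph{Small eigenvalues of the conformal Laplacian}, Geom. Funct. Anal. \textbf{13} (2003).

\bibitem[BR24]{BR} B. Botvinnik and J. Rosenberg, \emph{Generalized positive scalar curvature on spin$^c$ manifolds}, arXiv:2404.00703.

\bibitem[CHZ26]{CHZ} S. Cecchini, S. Hirsch and R. Zeidler, \emph{Stable 2-systoles, scalar curvature and spin$^c$ comass bounds}, arXiv:2604.25900.

\bibitem[DJ91]{DJ} M. Davis and T. Januszkiewicz, \emph{Convex polytopes, Coxeter orbifolds and torus actions}, Duke Math. J. \textbf{62} (1991).

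\bibitem[EF21]{EF} J. Ebert and G. Frenck, \emph{The Gromov--Lawson--Chernysh surgery theorem}, Bol. Soc. Mat. Mex. \textbf{27} (2021).

\bibitem[Fed74]{Federer} H. Federer, \emph{Real flat chains, cochains and variational problems}, Indiana Univ. Math. J. \textbf{24} (1974).

\bibitem[GGK96]{GGK} V. Ginzburg, V. Guillemin and Y. Karshon, \emph{Cobordism theory and localization formulas for Hamiltonian group actions}, Internat. Math. Res. Notices (1996).

\bibitem[GL80]{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. \textbf{111} (1980).

\bibitem[Gro96]{Gromov} M. Gromov, \emph{Positive curvature, macroscopic dimension, spectral gaps and higher signatures}, Functional analysis on the eve of the 21st century, Vol. II, Birkh\"auser, 1996.

\bibitem[Han08]{Hanke} B. Hanke, \emph{Positive scalar curvature with symmetry}, J. Reine Angew. Math. \textbf{614} (2008).

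\bibitem[HM03]{HM} A. Hattori and M. Masuda, \emph{Theory of multi-fans}, Osaka J. Math. \textbf{40} (2003).

\bibitem[KT93]{KT} Y. Karshon and S. Tolman, \emph{The moment map and line bundles over presymplectic toric manifolds}, J. Differential Geom. \textbf{38} (1993).

\bibitem[Kum26]{Kumar} A. Kumar, \emph{Stable systolic inequalities via mod $n$ covering}, arXiv:2604.26891.

\bibitem[Sar15]{Sarkar} S. Sarkar, \emph{Complex cobordism of quasitoric orbifolds}, Topology Appl. \textbf{194} (2015).

\bibitem[Sto92]{Stolz92} S. Stolz, \emph{Simply connected manifolds of positive scalar curvature}, Ann. of Math. \textbf{136} (1992).

\bibitem[Sto94]{Stolz94} S. Stolz, \emph{Splitting certain $M\mathrm{Spin}$-module spectra}, Topology \textbf{33} (1994).

\bibitem[Str26]{Stryker} D. Stryker, \emph{Stable 2-systole bounds in positive scalar curvature}, arXiv:2604.22106.

\bibitem[Tsi26]{Tsiamis} R. Tsiamis, \emph{Sharp systolic inequalities for K\"ahler manifolds}, arXiv:2605.20178.

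\bibitem[Zhu20]{Zhu} J. Zhu, \emph{Rigidity of area-minimizing 2-spheres in $n$-manifolds with positive scalar curvature}, Proc. Amer. Math. Soc. \textbf{148} (2020).

\end{thebibliography}

\end{document}
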